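\documentclass[11pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BA}{\mathbb{A}}\newcommand{\BB}{\mathbb{B}}\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}\newcommand{\fl}{\mathfrak{l}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}\newcommand{\ft}{\mathfrak{t}}\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\End}{\mathrm{End}}
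\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Lie}{\mathrm{Lie}}\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\rk}{\mathrm{rank}}\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Frob}{\mathrm{Frob}}\newcommand{\wh}{\widehat}
\newcommand{\half}{\tfrac12}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{On Sylvester's problem over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field. We prove that all but an arbitrarily small proportion of the prime elements of $F$ that split in $F(\sqrt{-3})$ become sums of two cubes in $F$ after multiplication by a factor from a finite set. The corresponding elliptic curves have analytic rank one. Nothing is assumed about the degree of $F$, its class number or its primes above $3$. We prove the same for the Jacobians of twisted Fermat quotients of every odd prime degree.
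\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a number field and $\alpha\in F^\times$. To write $\alpha$ as a sum of two cubes in $F$ is to find an affine point on the elliptic curve $E_\alpha:x^3+y^3=\alpha$. The classical case is that of a rational prime, and here Sylvester's conjecture has recently become a theorem.

\begin{thm}[Yin, Burungale--Tian]\label{syl}
Every prime $p\equiv 4,7,8 \bmod 9$ is a sum of two rational cubes.
\end{thm}

After an announcement of Elkies, partial results were obtained by Dasgupta and Voight \cite{DV} for the classes $4,7$ and by Yin \cite{Yin} for the class $8$. Yin then settled the classes $4,7$, and Burungale and Tian settled the class $8$; see \cite{BT}. Theorem \ref{syl} also follows from the converses to the Gross--Zagier--Kolyvagin theorem in the preprints \cite{Kriz,FW,OA}, the last of which is discussed in \cite{BTnotes}.

Heegner points exist over every totally real field, and the Birch and Swinnerton-Dyer conjecture predicts the following form of Sylvester's conjecture.

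\begin{conj}\label{conj}
Let $p$ be a prime element of a totally real field $F$. If $E_p/F$ has root number $-1$, then $p$ is a sum of two cubes in $F$.
\end{conj}

The proofs of Theorem \ref{syl} do not carry over. The explicit ones rest on identities between modular functions and on the arithmetic of $\BQ(\sqrt{-3})$. A Shimura curve over $F\ne\BQ$ has no cusps, and the class group of $F(\sqrt{-3})$ enters the $3$-descent. The converse theorems just cited have base field $\BQ$. For twisted Fermat curves over totally real fields, the closest earlier work is that of Diaconu and Tian \cite{DT}, who found infinitely many twists with nonzero central value. Our main result produces points for all primes in a large Chebotarev set, over every totally real field.

\begin{thm}\label{main}
Let $F$ be a totally real field, let $K=F(\sqrt{-3})$ and let $\varepsilon>0$. There are a finite set $\cD$ of nonzero integers of $F$, a finite abelian extension $H/K$ and a subset $\cC\subset\Gal(H/K)$ with $\#\cC>(1-\varepsilon)[H:K]$ such that the following holds. Let $p$ be a prime element of $F$ of sufficiently large norm with $p\cO_K=\fP\bar\fP$ and $\Frob_\fP\in\cC$. Then for some $D\in\cD$ we have
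\[\ord_{s=1}L(s,E_{Dp}/F)=\rk\, E_{Dp}(F)=1,\]
and the Tate--Shafarevich group of $E_{Dp}/F$ is finite. In particular $Dp$ is a sum of two cubes in $F$.
\end{thm}

\begin{coro}\label{density}
For every totally real field $F$ there is $D\in F^\times$ such that a set of prime ideals of positive upper density have a generator $p$ for which $Dp$ is a sum of two cubes in $F$. Moreover $\gg X/\log X$ classes of $F^\times/F^{\times3}$ contain an integer $\alpha$ with $|N\alpha|\le X$ for which $E_\alpha/F$ has analytic and algebraic rank one.
\end{coro}

Theorem \ref{main} falls short of Conjecture \ref{conj}. We cannot remove the factor $D$, the proof gives no bound for $\cD$, and the primes inert in $K$ are not treated. On the other hand, the proof uses no descent, and so it is not restricted to cubes. Let $\ell$ be an odd prime and $\zeta$ a primitive $\ell$-th root of unity. Fix $1\le a\le \ell-2$, and let $J_\alpha$ be the Jacobian of the twisted Fermat quotient $\alpha y^\ell=x^a(1-x)$. It has dimension $(\ell-1)/2$, and it is isogenous to $E_\alpha$ when $\ell=3$.

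\begin{thm}\label{fermat}
Let $F$ be a totally real field containing $\zeta+\zeta^{-1}$. Then Theorem \ref{main} holds with $K=F(\zeta)$ and with the conclusion that $J_{Dp}/F$ has finite Tate--Shafarevich group and
\[\ord_{s=1}L(s,J_{Dp}/F)=\rk\, J_{Dp}(F)=(\ell-1)/2 .\]
\end{thm}

Both theorems follow from Theorem \ref{hecke}, which applies to every self-dual Hecke character of $K$ of weight two.

We first find a single twist of analytic rank one by a first moment computation. We then spread the nontriviality of its Heegner point to other conductors, using the norm relations. Congruences between twists are the basis of Tian's induction \cite{Tian} and of the horizontal $p$-adic $L$-functions of Kriz and Nordentoft \cite{KN}. The spreading is easiest when the Euler factor in the norm relation is a unit. For $E_\alpha$ the opposite happens: $a_\fp-2$ is divisible by $3$ at every good prime $\fp$ split in $K$, and a cubic twist gives no congruence deeper than $3$.

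Two devices overcome this. We take the Heegner points of an auxiliary Rankin--Selberg convolution, as Burungale and Tian do \cite{BT20,BT}, but we choose its two Hecke characters to be incongruent. Only half of the Euler factor then vanishes, and that half can be exactly divisible by $1-\zeta$. We also start from a conductor at which the whole system of Heegner points is least divisible. If a new prime fails to give a nontrivial point, the failure produces a Heegner point that is moved by inertia at that prime modulo $1-\zeta$. This forces most of the remaining primes to succeed. Auxiliary split primes and division before a trace also occur in \cite{BT,OA}.

Section 2 collects facts on Kummer characters. Section 3 supplies the first twist of analytic rank one. The Heegner points are constructed in Section 4 and shown to be nontrivial in Section 5. Section 6 deduces the results stated above.

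\section{Kummer characters}

From now on $\ell$ is an odd prime, $F$ is totally real and $K=F(\zeta)$ is quadratic over $F$. Let $c$ be the conjugation of $K/F$ and $\eta$ its quadratic character. For a prime $v$ of $F$ we write $q_v$ for its norm. A prime $v\nmid\ell$ is unramified in $K$, and it splits if and only if $q_v\equiv1\bmod\ell$. Fix an embedding $\mu_\ell\subset\BC^\times$. For $\alpha\in F^\times$ let $\chi_\alpha$ be the Hecke character of $K$ that corresponds to $g\mapsto g(\sqrt[\ell]{\alpha})/\sqrt[\ell]{\alpha}$. On ideals prime to $\ell\alpha$ it is the $\ell$-th power residue symbol of $\alpha$.

We call a unitary Hecke character $\psi$ of $K$ \emph{self-dual} if $\psi|_{\BA_F^\times}=\eta$ and every archimedean component of $\psi$ is $z\mapsto(z/|z|)^{\pm1}$. Then $\psi^c=\psi^{-1}$, and the root number $\epsilon(\psi)$ is $\pm1$. The automorphic induction of $\psi$ to $\GL_2(\BA_F)$ is cuspidal of parallel weight two, with trivial central character. The $L$-functions of Hecke characters and of automorphic representations have centre $s=1/2$.

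\begin{lem}\label{kummer}
Let $\psi$ be self-dual. Let $\Sigma$ be a finite set of primes of $F$ containing those above $\ell$ and those where $\psi$ ramifies.
\begin{enumerate}
\item The character $\chi_\alpha$ is trivial on $\BA_F^\times$, so $\psi\chi_\alpha$ is self-dual. The conductor of $\chi_\alpha$ outside $\Sigma$ is $\fc\cO_K$, where $\fc$ is the product of the $v\notin\Sigma$ with $\ell\nmid\ord_v\alpha$.
\item If $\alpha\in F_v^{\times\ell}$ for every $v\in\Sigma$ that does not split in $K$, then $\epsilon(\psi\chi_\alpha)=\epsilon(\psi)\eta(\fc)$.
\item Both root numbers occur among the $\psi\chi_\alpha$ with $\alpha\in F_v^{\times\ell}$ for all $v\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Conjugation inverts $\mu_\ell$ and fixes $\alpha$, so $\chi_\alpha^c=\chi_\alpha^{-1}$. The restriction of $\chi_\alpha$ to $\BA_F^\times$ therefore has order dividing both $2$ and $\ell$. The statement on the conductor is tame Kummer theory.

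(2) Compute the local constants with an additive character $e$ of $\BA_K/K$ that is trivial on $\BA_F$. At a split place the two local constants have product $1$. At an archimedean place or a nonsplit place of $\Sigma$ the local component of $\chi=\chi_\alpha$ is trivial. At an inert $v\notin\Sigma$ the character $\psi_v$ is unramified and sends a uniformizer to $-1$. Hence
\[\epsilon(\psi_v\chi_v,e_v)=(-1)^{\ord_v\fc}\,\epsilon(\psi_v,e_v)\,\epsilon(\chi_v,e_v).\]
The last factor is $1$ by the theorem of Fr\"ohlich and Queyrut \cite{FQ}, because $\chi_v$ is trivial on $F_v^\times$.

(3) Take a prime element $\alpha$ of negative norm that is close to $1$ at the places of $\Sigma$. Then $\fc=(\alpha)$, and $\eta(\fc)=-1$ by the product formula.
\end{proof}

\section{A twist of analytic rank one}

Only the following statement from this section is used later.

\begin{thm}\label{seed}
Let $\psi$ be self-dual and let $\Sigma$ be a finite set of primes of $F$. There is $t\in F^\times$, lying in $F_v^{\times\ell}$ for all $v\in\Sigma$, such that $L(s,\psi\chi_t)$ has a simple zero at $s=1/2$.
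\end{thm}

We average over all $t$, squarefree or not, after inserting correction factors of the kind used for double Dirichlet series \cite{FHL,DT}. As in \cite{Petrow}, the derivative gives the main term a spare logarithm. Because of this we need no cancellation among Gauss sums. Implied constants in this section may depend on $F$, $\ell$, $\psi$, $\Sigma$ and the weight function.

\subsection{The family}
Enlarge $\Sigma$ so that it satisfies the hypothesis of Lemma \ref{kummer} and contains all primes of norm less than an absolute constant, which is fixed in the proof of Proposition \ref{moment}. After a further enlargement there is an ideal $\ff$ with support $\Sigma$ and with two properties. Every $t\equiv1\bmod^\times\ff$ is an $\ell$-th power at each place of $\Sigma$, and every unit congruent to $1$ modulo $\ff$ is an $\ell$-th power in $F$. The second property is Chevalley's theorem \cite{Chevalley}.

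Let $\cI$ be the group of fractional ideals of $F$ prime to $\Sigma$, and let $\cP=\{(t):t\equiv1\bmod^\times\ff\}$. For $\ft=(t)\in\cP$ the character $\chi_\ft=\chi_t$ depends only on $\ft$. No sign condition is imposed on $t$, so $\eta$ is nontrivial on $\cP$. Let $\cP_0\subset\cP$ be its kernel and put $h=[\cI:\cP_0]$. Our family is the set $\cT$ of integral ideals $\ft\in\cP$ with $\eta(\ft)=-\epsilon(\psi)$.

Write $L(s,\ft)=\prod_{v\notin\Sigma}L_v(s)$ for the $L$-function of $\psi\chi_\ft$ without its Euler factors above $\Sigma$. If $\ell\nmid\ord_v\ft$, then $L_v=1$. Otherwise $L_v(s)^{-1}=1-a_vq_v^{-s}+q_v^{-2s}$, with $a_v=0$ for inert $v$. By Lemma \ref{kummer}, the completed $L$-function is a constant multiple of
\[(N\fc)^z\,\Phi(z)\,L(\half+z,\ft),\]
which is an entire function of $z$ of parity $\epsilon(\psi)\eta(\fc)$. Here $\Phi$ collects the conductor of $\psi$, the discriminant, the gamma factors and the Euler factors above $\Sigma$, and is normalized by $\Phi(0)=1$. It does not depend on $\ft$. It is holomorphic for $\Re z>-1/2$ and decreases rapidly in vertical strips there.

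Suppose $k=\ord_v\ft\ge2$. Put $e_v=k-1$ if $\ell\nmid k$ and $e_v=k$ if $\ell\mid k$, and define
\[Q_v(s)=L_v(s)^{-1}+\eta(v)^{e_v}q_v^{e_v(1-2s)}L_v(1-s)^{-1},\qquad L^*(s,\ft)=L(s,\ft)\prod_{v^2\mid\ft}Q_v(s).\]
The function $q_v^{e_vz}Q_v(\half+z)$ has parity $\eta(v)^{e_v}$, and $\ft=\fc\prod_{v^2\mid \ft} v^{e_v}$. Hence $(N\ft)^z\Phi(z)L^*(\half+z,\ft)$ is odd for every $\ft\in\cT$.

Call the prime power $v^k$, with $k\ge2$, \emph{odd} if $\eta(v)^{e_v}=-1$. In this case $v$ is inert, $Q_v$ depends only on $v^k$, and
\begin{equation}\label{Qodd}
Q_v(\half)=0,\qquad Q_v'(\half)\ll k\log q_v .
\end{equation}
Let $\ft_0$ be either $(1)$ or an odd prime power $v^k$. For $\ft\in\cT$ exactly divisible by $\ft_0$ put
\[(L^*_{\ft_0},\kappa,r)=\begin{cases}(L^*,\,1,\,1)&\text{if }\ft_0=(1),\\ (L^*/Q_v,\,q_v^{e_v},\,0)&\text{if }\ft_0=v^k.\end{cases}\]
Then $(N\ft/\kappa)^z\Phi(z)L^*_{\ft_0}(\half+z,\ft)$ is entire of parity $(-1)^r$. Fix a smooth function $W\ge0$, not identically zero, with compact support in $(0,\infty)$ and with Mellin transform $\widetilde W$. We shall estimate
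\[\mathcal M(\ft_0)=\sum_{\ft\in\cT,\ \ft_0\parallel\ft}(L^*_{\ft_0})^{(r)}(\half,\ft)\,W(N\ft/X).\]

\subsection{A mean value estimate}
Let $\fa$ be an integral ideal of $K$ prime to $\Sigma$, and let $\cI(\fa)\subset\cI$ be the subgroup of ideals prime to $\fa\cap F$. The character $\fn\mapsto\chi_\fn(\fa)$ of $\cP_0\cap\cI(\fa)$ has $h$ extensions to $\cI(\fa)$. Denote the set of them by $\Xi(\fa)$. They are ray class characters of $F$, with conductors of norm $O(N\fa)$.

On elements of $F$ the power residue symbol is trivial at an inert prime, and it takes inverse values at two conjugate primes. So $\xi\in\Xi(\fa)$ ramifies at $v\notin\Sigma$ exactly when $v=\fP\bar\fP$ splits and $\ord_\fP\fa\not\equiv\ord_{\bar\fP}\fa\bmod\ell$. Call $\fa$ \emph{degenerate} if there is no such $v$. Equivalently, $\fa$ is an ideal of $F$ times an $\ell$-th power. The set $\Xi(\fa)$ contains the trivial character if and only if $\fa$ is degenerate, and then $\chi_\ft(\fa)=1$ whenever $\chi_\ft$ is unramified at $\fa$.

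Let $L(w,\xi)=\sum\xi(\fn)N\fn^{-w}$, summed over the integral $\fn\in\cI(\fa)$. Let $\omega_2(\fa)$ be the number of $v$ with $v^2\mid N_{K/F}\fa$. Outside $\Sigma$, the series $L(w,\xi)$ differs from the primitive $L$-function by at most $\omega_2(\fa)$ Euler factors. If $v^2\mid N_{K/F}\fa$, then $\fa$ is divisible by one of at most three ideals of norm $q_v^2$. It follows that for each fixed $b\ge1$
\begin{equation}\label{omega}
\sum_{N\fa\le Y}b^{\,\omega_2(\fa)}\ll Y\prod_v(1+3b\,q_v^{-2})\ll Y .
\end{equation}

\begin{lem}\label{mean}
There are $\delta\in(0,1/4)$ and $C>0$ such that, for $Y\ge1$ and $\Re w=\delta$,
\[\sum_{N\fa\le Y}\ \sum_{\xi\in\Xi(\fa)}|L(w,\xi)|\ll Y^{3/2-\delta}(1+|w|)^C .\]
\end{lem}

\begin{proof}
We omit fixed powers of $1+|w|$ from the estimates. The degenerate ideals contribute $O(Y)$ by \eqref{omega}. For the others put $u=1-\bar w$. The functional equation gives
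\[|L(w,\xi)|\ll b^{\,\omega_2(\fa)}(N\fa)^{1/2-\delta}|L(u,\xi)|\]
with an absolute constant $b$. By \eqref{omega} and Cauchy's inequality, it is enough to show that the sum of $|L(u,\xi)|^2$ over nondegenerate $\fa$ with $N\fa\le Y$ and $\xi\in\Xi(\fa)$ is $O(Y)$.

A smooth dyadic partition of unity gives $L(u,\xi)=\sum_BS_B(\xi)$, where $S_B$ is a smoothed sum over $N\fn\asymp B$. The subconvex bound for Hecke characters \cite[Theorem 1.1]{MV} gives a constant $\vartheta\in(0,1/4)$ with $L(\half+iy,\xi)\ll Y^{1/4-\vartheta}(1+|y|)^{O(1)}$. Take $\delta=\vartheta/4$. By Mellin inversion $S_B(\xi)\ll B^{\delta-1/2}Y^{1/4-\vartheta}$. So the terms with $B\ge Y^{1/2-\vartheta}$ add up to $O(1)$.

Now let $B<Y^{1/2-\vartheta}$. We extend the sum to all $\fa$, with weight $e^{-N\fa/Y}$, and open the square. The sum over $\xi$ detects $\cP_0$, and we obtain
\[\sum_{N\fa\le Y}\sum_\xi|S_B(\xi)|^2\ll B^{2\delta-2}\sum_{\substack{N\fn,\,N\fn'\asymp B\\ \fn/\fn'\in\cP_0}}\Big|\sum_{(\fa,\,\ff\fn\fn')=1}\chi_{\fn/\fn'}(\fa)\,e^{-N\fa/Y}\Big| .\]
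As $\ell\ge3$, there are $O(B)$ pairs for which $\fn/\fn'$ is an $\ell$-th power, and for each of them the inner sum is $O(Y)$. For any other pair $\chi_{\fn/\fn'}$ is a nontrivial Hecke character of $K$ whose conductor has norm $O(B^4)$. The convexity bound shows that the inner sum is then at most $Y^{1/2}B^{1+o(1)}\ll Y^{1-\vartheta/2}$. Altogether we get
\[\sum_{N\fa\le Y}\sum_\xi|S_B(\xi)|^2\ll YB^{2\delta}(B^{-1}+Y^{-\vartheta/2})\ll YB^{-\vartheta/2}.\]
Minkowski's inequality allows us to sum over the dyadic values of $B$.
\end{proof}

\subsection{The first moment}

\begin{prop}\label{moment}
There is a constant $c_0\ne0$ such that $\mathcal M((1))=c_0X\log X+O(X)$. For odd prime powers we have $\mathcal M(v^k)\ll Xq_v^{1-k-\delta}$, uniformly in $v$ and $k$.
\end{prop}

\begin{proof}
The parity in $z$ and Mellin inversion give
\begin{equation}\label{double}
\mathcal M(\ft_0)=\frac{2}{(2\pi i)^2}\int_{(2)}\int_{(2)}\Big(\sum_{\ft}\frac{L^*_{\ft_0}(\half+z,\ft)}{N\ft^{w}}\Big)X^{w+z}\kappa^{-z}\,\widetilde W(w+z)\Phi(z)\,\frac{dw\,dz}{z^{r+1}} .
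\end{equation}
For $k=\ord_v\ft\ge2$ we have $L_vQ_v=1+\gamma_v$, where
\[\gamma_v(s)=\eta(v)^{e_v}q_v^{(k-1)(1-2s)}\times\begin{cases}1&\text{if }\ell\nmid k,\\ q_v^{-1}L_v(s)/L_v(s-1)&\text{if }\ell\mid k.\end{cases}\]
In the second case we used $L_v(1-s)^{-1}=q_v^{2s-2}L_v(s-1)^{-1}$. The quotient $L_v(s)/L_v(s-1)$ is the sum of $\psi\chi_\ft(\fa)N\fa^{-s}\prod_{\fP\mid\fa}(1-N\fP)$ over the ideals $\fa$ supported above $v$. Expanding the product of the $1+\gamma_v$ therefore gives
\begin{equation}\label{expand}
L^*_{\ft_0}(\half+z,\ft)=\sum_{\ft=\ft_0\fb\fn}\beta(\fb)^{-z}\sum_{\fa}c_\fb(\fa)\,\psi(\fa)\chi_\ft(\fa)\,N\fa^{-1/2-z}.
\end{equation}
Here $\ft_0,\fb,\fn$ are pairwise coprime, and every prime factor of $\fb$ occurs at least twice. The ideal $\fa$ is prime to $\ff\fn$ and to the primes whose exponent in $\ft_0\fb$ is not divisible by $\ell$. The coefficients $c_\fb(\fa)$ are products of local terms and do not depend on $\fn$. Moreover
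\[\beta(\fb)=\prod_{v^k\parallel\fb}q_v^{2k-2}\ge N\fb,\qquad |c_\fb(\fa)|\le\rho(\fb):=\prod_{v^3\mid\fb}q_v .\]

Insert \eqref{expand} in \eqref{double} and fix $\fb$ and $\fa$. The condition $\ft_0\fb\fn\in\cT$ confines $\fn$ to one coset of $\cP_0$. As a function of $\fn$, the indicator of this coset times $\chi_\ft(\fa)$ equals $h^{-1}\sum_{\xi\in\Xi(\fa)}c_\xi\,\xi(\fn)$ with $|c_\xi|=1$. So the sum over $\fn$ is the same combination of the $L(w,\xi)$, with the Euler factors at $\ft_0\fb$ removed. In each term move the $w$-line to $\Re w=\delta$. We cross a pole at $w=1$ exactly when $\fa$ is degenerate.

\emph{The shifted integrals.} Put $Y_0=X/(\kappa\beta(\fb))$. Move the $z$-line to $\Re z=1/2$ if $N\fa\le Y_0$, and leave it at $\Re z=2$ otherwise. Let $\omega(\fb)$ be the number of prime factors of $\fb$. By Lemma \ref{mean}, the ideals with $Y\le N\fa<2Y$ contribute
\[\ll 2^{\omega(\fb)}\rho(\fb)\Big(\frac{X}{N(\ft_0\fb)}\Big)^{\delta}\,Y^{1-\delta}\min\{(Y_0/Y)^{1/2},(Y_0/Y)^2\}.\]
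The last two factors sum to $O(Y_0^{1-\delta})$ over dyadic $Y\ge 1$. The total is therefore
\[\ll X(N\ft_0)^{-\delta}\kappa^{\delta-1}\sum_\fb\frac{2^{\omega(\fb)}\rho(\fb)}{N\fb}\ll X(N\ft_0)^{-\delta}\kappa^{\delta-1},\]
because the Euler factors of the sum over $\fb$ are $1+O(q_v^{-2})$. This is $O(X)$ for $\ft_0=(1)$. It is $O(Xq_v^{1-k-\delta})$ for $\ft_0=v^k$, since $\kappa\ge q_v^{k-1}$.

\emph{The residues.} They add up to
\begin{equation}\label{res}
\frac{2}{2\pi i}\int_{(2)}Z(\half+z)\,X^{1+z}\kappa^{-z}\,\widetilde W(1+z)\Phi(z)\frac{dz}{z^{r+1}},\qquad Z(s)=\frac{\mathrm{Res}_{w=1}\zeta_F^\Sigma(w)}{h}\prod_{v\notin\Sigma}Z_v(s).
\end{equation}
Let $v\nmid\ft_0$. Then $Z_v(s)$ is $1$ plus $(1-q_v^{-1})$ times the sum of
\[N\fb^{-1}\beta(\fb)^{1/2-s}c_\fb(\fa)\psi(\fa)N\fa^{-s}\]
over the pairs $(\fb,\fa)\ne((1),(1))$ supported at $v$ with $\fa$ degenerate. Assume $\Re s\ge9/20$. The pair $((1),v\cO_K)$ gives $\eta(v)q_v^{-2s}$. The other pairs with $\fb=(1)$ have $N\fa\ge q_v^3$, and together they give $O(q_v^{-27/20})$. The pairs with $\fb\ne(1)$ give $O(q_v^{-9/5})$. Hence
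\[Z_v(s)=(1-\eta(v)q_v^{-2s})^{-1}\big(1+O(q_v^{-5/4})\big)\]
with an absolute implied constant. We choose the constant in the definition of $\Sigma$ so that the last factor is nonzero for all $v\notin\Sigma$. If $\ft_0=v^k$, the factor at $v$ is $O(q_v^{-k})$.

Thus $Z(s)$ is $L(2s,\eta)$ times a function that is holomorphic and $O(N\ft_0^{-1})$ for $\Re s\ge9/20$. When $\ft_0=(1)$ we have $Z(\half)\ne0$, as $L(1,\eta)\neq0$. Move the line in \eqref{res} to $\Re z=-1/20$. For $\ft_0=(1)$ the double pole gives $2Z(\half)\widetilde W(1)X\log X+O(X)$. For $\ft_0=v^k$ we get $O(Xq_v^{-k})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seed}]
For $\ft\in\cT$ put
\[\Delta(\ft)=(L^*)'(\half,\ft)-\sum_{v^k\parallel\ft,\ v^k\text{ odd}}Q_v'(\half)\,L^*_{v^k}(\half,\ft).\]
The series $\sum_v\sum_{k\ge2}kq_v^{1-k-\delta}\log q_v$ converges. So \eqref{Qodd} and Proposition \ref{moment} give
\[\sum_{\ft\in\cT}\Delta(\ft)W(N\ft/X)=c_0X\log X+O(X),\]
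and $\Delta(\ft)\ne0$ for some $\ft$. If exactly one odd prime power exactly divides $\ft$, then $\Delta(\ft)=0$ by the product rule. If several do, then every term of $\Delta(\ft)$ is zero. So for our $\ft$ there is none. Then $\psi\chi_\ft$ has root number $-1$, and $\Delta(\ft)=L'(\half,\ft)\prod Q_v(\half)$. Hence $L'(\half,\ft)\neq0$. The Euler factors above $\Sigma$ are finite and nonzero at $s=1/2$.
\end{proof}

\section{Construction of Heegner points}\label{construction}

\subsection{The Gross--Zagier formula}
We use the language of \cite[Chapter 1]{YZZ}. Let $\pi$ be a cuspidal representation of $\GL_2(\BA_F)$ of parallel weight two, whose central character $\omega_\pi$ has finite order. Let $\BB$ be a totally definite incoherent quaternion algebra over $\BA_F$ that contains $\BA_K$ and to which $\pi$ transfers. The group $\BB_f^\times$ acts on the right on the tower of Shimura curves $X=\varprojlim X_U$ over $F$.

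There are a simple abelian variety $A/F$ and an embedding of $M=\End(A)\otimes\BQ$ in $\BC$ with the following property. If $\pi_A$ is the space of quasi-morphisms $X_U\to A$ that kill the Hodge class, then $\pi_A\otimes_M\BC$ is the transfer of $\pi$. Fix a point $P\in X(K^{\ab})$ that is fixed by $K^\times$. By Shimura reciprocity, $\Gal(K^{\ab}/K)$ acts on $P$ through $\wh K^\times$. For $f\in\pi_A$ and a Hecke character $\chi$ of $K$ of finite order with $\omega_\pi\cdot\chi|_{\BA_F^\times}=1$, put
\[P_\chi(f)=\int_{\wh K^\times/\overline{K^\times}}f(Pt)\otimes\chi(t)\,dt\ \in\ A(K^{\ab})_\BQ\otimes_M\BC .\]
We need only the following consequence of the formula of Yuan, Zhang and Zhang and the local theorem of Tunnell and Saito \cite[Theorems 1.2 and 1.3]{YZZ}.

\begin{thm}\label{GZ}
The function $L(s,\pi_K\otimes\chi)$ has a simple zero at $s=1/2$ if and only if $P_\chi(f)\ne0$ for some $\BB$ and some $f\in\pi_A$.
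\end{thm}

\subsection{The auxiliary convolution}
Fix a self-dual character $\psi$. Fix also a finite set $T_0$ of primes of $F$ that contains those above $\ell$ and those where $\psi$ ramifies. Choose distinct primes $\fq,\fr\notin T_0$, with $\fq$ inert in $K$.

Twist $\psi$ by an element of valuation $1$ at $\fq$ and apply Theorem \ref{seed}. This gives $\alpha_1\in F^\times$ such that
\[\ord_\fq\alpha_1\equiv1\bmod\ell,\qquad \psi_1:=\psi\chi_{\alpha_1},\qquad\ord_{s=1/2}L(s,\psi_1)=1 .\]
Next take a quadratic character $\nu_0$ of $F$ that is ramified at $\fr$. By Lemma \ref{kummer}(3) there is $\alpha_2\in F^\times$, an $\ell$-th power at $\fr$, such that $\psi\chi_{\alpha_2}\cdot(\nu_0\circ N_{K/F})$ has root number $+1$. By Friedberg and Hoffstein \cite[Theorem B]{FH}, a cuspidal representation of $\mathrm{PGL}_2(\BA_F)$ with root number $+1$ has a quadratic twist with nonzero central value, and the twisting character can be taken trivial at any finite set of places. So there is a quadratic character $\nu$, ramified at $\fr$, such that
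\[\psi_2:=\psi\chi_{\alpha_2}\cdot(\nu\circ N_{K/F}),\qquad L(\half,\psi_2)\ne0 .\]

The character $\psi_2/\psi_1$ has finite order and is inverted by $c$. Send $g\in\Gal(\bar F/K)$ to $\mathrm{diag}((\psi_2/\psi_1)(g),1)$, and send a complex conjugation to $\smat0110$. This defines a projective representation of $\Gal(\bar F/F)$, which lifts to a linear one by Tate's theorem \cite[\S6]{Serre}. Restricting the lift to $K$, we find a character $\phi$ of finite order with $\phi/\phi^c=\psi_2/\psi_1$.

Let $\pi$ be the automorphic induction of $\psi_1\phi$. It has parallel weight two and central character $\phi|_{\BA_F^\times}$. Since $(\psi_1\phi)^c\phi^{-1}=\psi_2^{-1}$, we have for all $\alpha\in F^\times$
\begin{equation}\label{factor}
L(s,\pi_K\otimes\phi^{-1}\chi_\alpha)=L(s,\psi_1\chi_\alpha)\,L(s,\psi_2^{-1}\chi_\alpha).
\end{equation}
For $\alpha=1$ this has a simple zero, because $L(s,\psi_2^{-1})=L(s,\psi_2)$. By Theorem \ref{GZ} we can fix $\BB$ and $f\in\pi_A$ with $P_{\phi^{-1}}(f)\ne0$. After multiplication by an integer, $f$ is a morphism $X_U\to A$ for some $U=\prod U_v$.

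\subsection{The system of points}
Let $\Sigma$ now denote a finite set of primes that contains $T_0$, $\fq$, $\fr$, the primes dividing $\alpha_1$, and the primes where $\psi_2$ or $\phi$ ramifies. We take it so large that $U_v=\GL_2(\cO_v)\supset\cO_{K,v}^\times$ for $v\notin\Sigma$. For split $v\notin\Sigma$ we choose coordinates in which $K_v$ is the diagonal algebra.

The letter $S$ will always denote a finite set of primes outside $\Sigma$ that split in $K$. Let $\cX_S\subset F^\times/F^{\times\ell}$ be the finite group of classes $\alpha$ such that
\[\ell\mid\ord_v\alpha\ \text{ for }v\notin\Sigma\cup S,\qquad \alpha\in F_v^{\times\ell}\ \text{ for nonsplit }v\in\Sigma .\]
Put $G_S=\Hom(\cX_S,\mu_\ell)$. The characters $\chi_\alpha$ define a map $t\mapsto[t]$ from $\wh K^\times$, or from $\Gal(K^\ab/K)$, onto $G_S$. We abbreviate $S\cup\{\fp\}$ to $S\fp$.

\begin{lem}\label{enough}
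After adding finitely many split primes to $\Sigma$, the following holds for every $S$ and every split $\fp\notin\Sigma\cup S$. The kernel of $\pr:G_{S\fp}\to G_S$ has order $\ell$. It is generated by $\sigma_\fp:\alpha\mapsto\zeta^{\ord_\fp\alpha}$, and it is the image of the inertia group of either prime above $\fp$.
\end{lem}

\begin{proof}
Divide $\BA_F^\times/F^\times\BA_F^{\times\ell}$ by the local units at all primes other than the nonsplit primes of $\Sigma$. The quotient is finite of odd order, so its class field is linearly disjoint from $K$. It is therefore generated by primes that split in $K$, and we add such generators to $\Sigma$. Expressing the class of $\fp$ in terms of them gives $\alpha\in\cX_{\{\fp\}}$ with $\ord_\fp\alpha\equiv1\bmod\ell$. So $\cX_S$ has index $\ell$ in $\cX_{S\fp}$. The rest is Kummer theory.
\end{proof}

Choose an open subgroup $V=\prod V_v$ of $\wh\cO_K^\times\cap U$ with $V_v=\cO_{K,v}^\times$ for $v\notin\Sigma$. For $v\in\Sigma$ we take $V_v$ so small that it is killed by $\phi_v$ and consists of $\ell$-th powers congruent to $1$ modulo $\ell$. If $u\in K^\times\cap V$, then $u/u^c$ is a root of unity congruent to $1$ modulo $\ell$. Hence
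\begin{equation}\label{units}
K^\times\cap V\subset F^\times .
\end{equation}
Let $V_S\subset V$ be the subgroup of elements whose component $(x,y)$ at each $v\in S$ satisfies $x\equiv y\bmod v$. Let $\varpi_v$ be a uniformizer of $F_v$ and put $g_S=\prod_{v\in S}\smat{\varpi_v}{1}{0}{1}$. Then $g_S^{-1}V_Sg_S\subset U$, and $V_S$ is killed by $\phi$ and by $t\mapsto[t]$.

Define algebraic Hecke characters by
\[\Psi_1(\fP)=(N\fP)^{1/2}\psi_1(\fP),\qquad\Psi_2(\fP)=(N\fP)^{1/2}\psi_2(\fP)^{-1}.\]
Let $M'\subset\BC$ be a number field that contains $M$, $\mu_\ell$ and the values of $\phi,\Psi_1,\Psi_2$. Our Heegner points are the coefficients of
\[Y_S=\sum_{t\in\wh K^\times/K^\times V_S}f(Ptg_S)\otimes\phi(t)^{-1}[t]\ \in\ \big(A(K^\ab)_\BQ\otimes_MM'\big)[G_S].\]
The value of $Y_S$ at the character $\alpha\in\cX_S$ of $G_S$ is a nonzero multiple of $P_{\phi^{-1}\chi_\alpha}(g_Sf)$.

\begin{lem}\label{norm}
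Let $\fp\notin\Sigma\cup S$ split as $\fP\bar\fP$. Then $\pr(Y_{S\fp})=-\phi(\fP)[\fP]^{-1}e_\fP\,Y_S$, where
\[e_\fP=1-\big(\Psi_1(\fP)+\Psi_2(\fP)\big)[\fP]+q_\fp^{-1}\Psi_1(\fP)\Psi_2(\fP)[\fP]^2 .\]
\end{lem}

\begin{proof}
By \eqref{units}, the kernel of $\wh K^\times/K^\times V_{S\fp}\to\wh K^\times/K^\times V_S$ is $V_S/V_{S\fp}$. It is represented by the elements $\mathrm{diag}(x,1)$ at $\fp$, with $x$ running over $(\cO_F/\fp)^\times$. These carry $\smat{\varpi_\fp}101U_\fp$ to the cosets $\smat{\varpi_\fp}x01U_\fp$. The Hecke operator $T_\fp$ involves these cosets and two more, which are those of the uniformizers at $\fP$ and $\bar\fP$. Therefore
\[\pr(Y_{S\fp})=\big(a_\fp-\phi(\fP)[\fP]^{-1}-\phi(\bar\fP)[\bar\fP]^{-1}\big)Y_S,\]
where the eigenvalue of $T_\fp$ on $f$ is
\[a_\fp=q_\fp^{1/2}\big(\psi_1\phi(\fP)+\psi_1\phi(\bar\fP)\big)=\phi(\fP)\big(\Psi_1(\fP)+\Psi_2(\fP)\big).\]
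It remains to use $[\bar\fP]=[\fP]^{-1}$ and $\phi(\bar\fP)/\phi(\fP)=q_\fp^{-1}\Psi_1(\fP)\Psi_2(\fP)$.
\end{proof}

We now replace the points by their $\ell$-adic logarithms.

\begin{prop}\label{system}
There are a prime $\fl\mid\ell$ of $M'$, with completed local ring $(R,\fm)$, and elements $\theta_S\in R[G_S]$ with the following properties.
\begin{enumerate}
\item For some $S$ we have $\theta_S\not\equiv0\bmod\fm$.
\item If $\fp=\fP\bar\fP\notin\Sigma\cup S$ and $\Psi_2(\fP)\not\equiv1\bmod\fm$, then for some $u\in R[G_S]^\times$
\[\pr(\theta_{S\fp})\equiv u\,\big(\Psi_1(\fP)[\fP]-1\big)\,\theta_S\mod\ell .\]
\item If $\alpha\in\cX_S$ and $\theta_S(\alpha)\ne0$, then $L(s,\psi_1\chi_\alpha)$ has a simple zero at $s=1/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Group the terms of $Y_S$ according to the value of $(\phi(t),[t])$. By Shimura reciprocity, the sum of the points in each group is defined over the field cut out by $\phi$ and by the $\chi_\alpha$ with $\alpha\in\cX_S$. A finite extension of $\BQ_\ell$ has only finitely many extensions of degree $\ell$. So a fixed embedding $\bar\BQ\subset\bar\BQ_\ell$ sends all these fields, for all $S$, into one finite extension $\mathcal K$ of $\BQ_\ell$.

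The logarithm $A(\mathcal K)\to\Lie(A_{\mathcal K})$ commutes with $\End(A)$, has finite kernel and has compact image. It embeds $A(\mathcal K)_\BQ\otimes_MM'$ in a finitely generated module over $M'\otimes\BQ_\ell$. Choose $\fl$ and a linear map from this module to $M'_\fl$ that does not kill $Y_\emptyset(1)$. This is possible because $P_{\phi^{-1}}(f)\neq0$. Let $\theta_S$ be the image of $Y_S$. By compactness the valuations of the coefficients of all the $\theta_S$ are bounded below. We rescale the linear map so that their minimum is $0$, and this gives (1).

Since $q_\fp\equiv1\bmod\ell$, we have
\[e_\fP\equiv(1-\Psi_1(\fP)[\fP])(1-\Psi_2(\fP)[\fP])\mod\ell .\]
The ring $R[G_S]$ is local, and under the hypothesis of (2) the second factor is a unit. So (2) follows from Lemma \ref{norm}.

In (3), Theorem \ref{GZ} shows that the product \eqref{factor} has a simple zero. Lemma \ref{kummer}(2) gives $\epsilon(\psi_1\chi_\alpha)=\epsilon(\psi_1)=-1$, because the primes of $S$ split. So the zero belongs to the first factor.
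\end{proof}

\section{Nontriviality of Heegner points}

Keep the notation of Section \ref{construction}. Put $\lambda=1-\zeta\in R$, and note that $\ell\in\lambda^2R\subset\lambda\fm$. Let $\cG=\Gal(K^\ab/K)$. We regard $\Psi_1$ and $\Psi_2$ as continuous characters $\cG\to R^\times$ sending $\Frob_\fP$ to $\Psi_i(\fP)$. Call $g\in\cG$ \emph{regular} if $\Psi_2(g)\not\equiv1\bmod\fm$. For each $S$ we have a homomorphism
\[\rho_S:\cG\to R[G_S]^\times,\qquad g\mapsto\Psi_1(g)[g],\]
and two open subgroups
\[\cG_1(S)=\{g:\rho_S(g)\theta_S\equiv\theta_S\bmod\lambda\},\qquad \cG_2(S)=\{g:\rho_S(g)\theta_S\equiv\theta_S\bmod\lambda\fm\}.\]
Say that a split prime $\fp\notin\Sigma\cup S$ is \emph{good for $S$} if $\theta_{S\fp}(\alpha)\ne0$ for some $\alpha\in\cX_{S\fp}$ with $\ord_\fp\alpha\equiv1\bmod\ell$.

\begin{lem}\label{key}
Suppose that $\fp=\fP\bar\fP\notin\Sigma\cup S$ is not good for $S$ and that $\Frob_\fP$ is regular.
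\begin{enumerate}
\item We have $\Frob_\fP\in\cG_1(S)$.
\item If $\Frob_\fP\notin\cG_2(S)$, then $(\sigma_\fp-1)\theta_{S\fp}\not\equiv0\bmod\fm$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\sigma=\sigma_\fp$. The group $G_{S\fp}$ has exponent $\ell$, so Lemma \ref{enough} allows us to write $R[G_{S\fp}]=R[G_S][\sigma]/(\sigma^\ell-1)$. The map $\pr$ is the substitution $\sigma=1$. By hypothesis $\theta_{S\fp}$ vanishes at every character that sends $\sigma$ to $\zeta$. Hence the substitution $\sigma=\zeta$ kills it, and
\[\theta_{S\fp}=(\sigma-\zeta)\,\theta',\qquad\theta'\in R[G_{S\fp}].\]
Proposition \ref{system}(2) gives
\[\lambda\,\pr(\theta')\equiv u\,\big(\rho_S(\Frob_\fP)-1\big)\theta_S\mod\lambda\fm .\]
This proves (1). Under the hypothesis of (2) it shows that $\pr(\theta')\not\equiv0\bmod\fm$. Modulo $\fm$ our ring is $(R/\fm)[G_S][\sigma]/(\sigma-1)^\ell$, and in it $(\sigma-1)\theta_{S\fp}=(\sigma-1)^2\theta'$. Expand this in powers of $\sigma-1$. As $\ell\ge3$, the term $\pr(\theta')(\sigma-1)^2$ is nonzero.
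\end{proof}

\begin{prop}\label{step}
There are a set $S$, an open subgroup $\cG'\subset\cG$ and an element $\tau\notin\cG'$ with the following properties. The element $\tau$ lies in the pro-$\ell$ part of the inertia group of a prime not above $T_0$. All but finitely many split primes $\fp=\fP\bar\fP$ such that $\Frob_\fP$ is regular and not in $\cG'$ are good for $S$.
\end{prop}

\begin{proof}
By Proposition \ref{system}(1) there is $S_0$ with $\theta_{S_0}\not\equiv0\bmod\fm$. Consider the split primes $\fp=\fP\bar\fP$ such that $\Frob_\fP$ is regular and not in $\cG_2(S_0)$.

Suppose first that all but finitely many of them are good for $S_0$. Take $S=S_0$ and $\cG'=\cG_2(S_0)$. Since $\psi$ is unramified at $\fq$ and $\ell\nmid\ord_\fq\alpha_1$, the pro-$\ell$ part of the inertia group at $\fq$ contains an element $\tau$ with $\Psi_1(\tau)=\zeta$. We have $[\tau]=1$, because $\fq$ is a nonsplit prime of $\Sigma$. So $(\rho_S(\tau)-1)\theta_S=-\lambda\theta_S$. This is nonzero modulo $\lambda\fm$, and hence $\tau\notin\cG'$.

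Otherwise one of these primes, say $\fp_0\notin\Sigma\cup S_0$, is not good for $S_0$. Take $S=S_0\fp_0$ and $\cG'=\cG_1(S)$. Choose $\tau$ in the pro-$\ell$ part of an inertia group above $\fp_0$ with $[\tau]=\sigma_{\fp_0}$. Then $\Psi_1(\tau)=1$, and $\tau\notin\cG'$ by Lemma \ref{key}(2). The last assertion of the proposition is Lemma \ref{key}(1) for the new set $S$.
\end{proof}

We can now prove the general nonvanishing theorem. Let $T$ be a finite set of primes of $F$. Say that $\fp\notin T$ has a \emph{simple twist outside $T$} if there is $\alpha\in F^\times$ such that
\begin{enumerate}
\item[(a)] $\ord_\fp\alpha\equiv1\bmod\ell$, and $\ell\mid\ord_v\alpha$ for all $v\notin T\cup\{\fp\}$;
\item[(b)] $L(s,\psi\chi_\alpha)$ has a simple zero at $s=1/2$;
\item[(c)] $\ell\nmid\ord_\fq\alpha$ for some inert prime $\fq\nmid\ell$ at which $\psi$ is unramified.
\end{enumerate}

\begin{thm}\label{hecke}
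Let $\psi$ be a self-dual Hecke character of $K$ and let $\varepsilon>0$. There are a finite set $T$, a finite abelian extension $H/K$ unramified outside $T$, and a subset $\cC\subset\Gal(H/K)$ with $\#\cC>(1-\varepsilon)[H:K]$, such that every split prime $\fp=\fP\bar\fP\notin T$ with $\Frob_\fP\in\cC$ has a simple twist outside $T$.
\end{thm}

\begin{proof}
We construct triples $(T,H,\cC)$ with the last property by induction, starting from $H=K$ and $\cC=\emptyset$. It is enough to show that the proportion of $\Gal(H/K)$ outside $\cC$ can always be multiplied by a factor of at most $3/4$.

Given $(T,H,\cC)$, carry out the construction of Section \ref{construction} with a set $T_0\supset T$. Take $S$, $\cG'$ and $\tau$ from Proposition \ref{step}. Let $\cC'\subset\cG$ be the open and closed set of regular elements that are not in $\cG'$. For all but finitely many split $\fp$ with $\Frob_\fP\in\cC'$, there is $\alpha\in\cX_{S\fp}$ with $\ord_\fp\alpha\equiv1\bmod \ell$ and $\theta_{S\fp}(\alpha)\ne0$. By Proposition \ref{system}(3), the element $\alpha_1\alpha$ satisfies (a), (b) and (c) for the set $\Sigma\cup S$.

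We claim that $\cC'$ fills at least a quarter of each coset of $\Gal(K^\ab/H)$. Since $\nu$ ramifies at $\fr$ and $K/F$ does not, an inertia group above $\fr$ contains an element $\tau'$ with $\Psi_2(\tau')=-1$. Both $\tau$ and $\tau'$ lie in $\Gal(K^\ab/H)$, because $H$ is unramified outside $T_0$. For every $g$ at least one of $g$ and $g\tau'$ is regular. So the regular elements fill at least half of each coset. They are stable under multiplication by $\tau$, because $(R/\fm)^\times$ has order prime to $\ell$. At most one of $g$ and $g\tau$ lies in $\cG'$, so at least half of the regular elements of the coset lie in $\cC'$. This proves the claim.

Now enlarge $H$ so that $\cC'$ is a union of cosets, and replace $\cC$ by the union of $\cC'$ with the preimage of $\cC$. Add to $T$ the set $\Sigma\cup S$, the newly ramified primes and the finitely many exceptional primes.
\end{proof}

\section{Rational points}

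We recall how the theorem of Gross--Zagier and Kolyvagin applies to our twists. Condition (c) is there to provide a Shimura curve when $[F:\BQ]$ is even.

\begin{prop}\label{GZK}
Let $\alpha$ satisfy \textup{(b)} and \textup{(c)}, and let $\pi$ be the automorphic induction of $\psi\chi_\alpha$. Let $J/F$ be an abelian variety whose $L$-function is a product of $L$-functions of Galois conjugates of $\pi$, shifted by $1/2$. Then
\[\ord_{s=1}L(s,J/F)=\rk\,J(F)=\dim J,\]
and the Tate--Shafarevich group of $J/F$ is finite.
\end{prop}

\begin{proof}
By (c), the component $\pi_\fq$ is supercuspidal of depth zero. Its transfer to the quaternion division algebra is a two-dimensional representation of a dihedral quotient. The multiplicative group of a ramified quadratic extension acts through a reflection, so it has a fixed vector.

Consider the totally imaginary quadratic extensions $K'/F$ with the following local behaviour. The primes other than $\fq$ at which $\pi$ ramifies split in $K'$. The prime $\fq$ splits if $[F:\BQ]$ is odd and ramifies if $[F:\BQ]$ is even. Then $K'\ne K$, and $\pi_{K'}$ has root number $-1$ by the criterion of Tunnell and Saito. So the twist of $\pi$ by the character of $K'/F$ has root number $+1$. By \cite[Theorem B]{FH} we can choose $K'$ so that this twist has nonzero central value. Then $L(s,\pi_{K'})$ has a simple zero.

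Let $A$ be the simple abelian variety attached to $\pi$. Theorem \ref{GZ} holds equally for $K'$. It gives a Heegner point of infinite order in $A(K')$, and it shows that the $L$-function of every Galois conjugate of $\pi_{K'}$ has a simple zero. The variety $A$ does not acquire complex multiplication over $K'$. So Nekov\'a\v r's theorem \cite[Theorem 3.2]{Nekovar} shows that $A(K')$ has rank $\dim A$ and that the Tate--Shafarevich group of $A/K'$ is finite.

The conjugation of $K'/F$ acts on the Heegner point through the normalizer of the torus. By \cite[Theorem 4]{Prasad} it acts, modulo torsion, by $-\epsilon(\pi)=1$. So $A(F)$ has rank $\dim A$. The conjugates of $\pi$ all have root number $-1$, so each of their $L$-functions has a simple zero. Finally $J$ is isogenous to a power of $A$, by Faltings' isogeny theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{fermat}]
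Over $K$, the automorphism $y\mapsto\zeta y$ gives $J_1$ complex multiplication by $\BZ[\zeta]$. The associated Hecke character is given by Jacobi sums \cite{Weil}. Let $\psi$ be its unitary normalization. The action of $\BZ[\zeta+\zeta^{-1}]$ is defined over $F$, and the Weil pairing shows that the two-dimensional Galois representations of $J_1/F$ have cyclotomic determinant. So $\psi$ is self-dual. For a suitable embedding $\mu_\ell\subset\BC^\times$, the character of the twist $J_\alpha$ is $\psi\chi_\alpha$. Thus Proposition \ref{GZK} applies to $J_\alpha$ whenever $\alpha$ satisfies (b) and (c).

Take $T$, $H$ and $\cC$ from Theorem \ref{hecke}. The classes in $F^\times/F^{\times\ell}$ whose valuations outside $T$ are divisible by $\ell$ form a finite group. Let $\cD$ be a set of integral representatives for it. Let $p$ generate a split prime outside $T$ that has a factor with Frobenius in $\cC$. By (a), the element $\alpha$ provided by Theorem \ref{hecke} is $Dp$ times an $\ell$-th power for some $D\in\cD$. Hence $J_\alpha\cong J_{Dp}$, and Theorem \ref{fermat} follows.

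For $\ell=3$ the curve $J_\alpha$ is $y^2=x^3+\alpha^2/4$, which is $3$-isogenous to $E_\alpha$. A point of infinite order on $E_\alpha$ is affine. This proves Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
The primes of $F$ that split completely in both $K$ and the Hilbert class field of $F$ have positive density, and they are principal. Take $\varepsilon$ smaller than this density. By Chebotarev's theorem, Theorem \ref{main} then applies to $\gg X/\log X$ of these primes with norm at most $X$. Distinct primes that divide no element of $\cD$ give distinct classes $Dp$ modulo cubes, which proves the second assertion. Since $\cD$ is finite, one $D$ serves for a set of positive upper density.
\end{proof}

\end{document}
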